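\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\ddim}{\mathrm{ddim}}
\newcommand{\cW}{\mathcal W}
\newcommand{\tO}{\widetilde O}

\title{Near-Optimal Coresets for Capacitated and Fair Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how far a data set can be compressed while preserving, within a factor $1\pm\eps$, the cost of every $k$-clustering under every capacity or fairness constraint. Unless their size is exponential in the dimension, the known \emph{coresets} of this kind have size at least quadratic in $k$. Without constraints, near-linear size suffices. We close this gap. For $k$-median and $k$-means we show the following.
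\begin{itemize}
\item Capacity constraints admit coresets of size $\tO(k\eps^{-2}\log N)$ in any metric with $N$ candidate centers. In Euclidean space of any dimension, the size is $\tO(k\eps^{-3})$ for $k$-median and $\tO(k\eps^{-4})$ for $k$-means. For large $k$, these match the lower bounds for unconstrained clustering.
\item Fairness constraints on $\ell$ overlapping groups, occurring in $\Gamma$ combinations, add only $2k\Gamma+\tO(k\ell\eps^{-2})$ points. Earlier constructions multiply the whole size by $\Gamma$.
\item In general metrics both additional terms are necessary, the second one when $k\ge\eps^{-2}$.
\end{itemize}
The construction uses an arbitrary constant-factor algorithm for unconstrained clustering as a black box.
\end{abstract}

\section{Introduction}

Data sets are often too large to be clustered directly. A standard remedy is to replace the data by a \emph{coreset}, a small weighted subset on which every candidate solution has nearly its true cost~\cite{HM04}. Coresets can be merged, which makes them useful in streaming and distributed computation, and they underlie many parameterized approximation algorithms. For vanilla (unconstrained) $k$-median and $k$-means, a long line of work~\cite{Chen09,FL11,CSS21,CLSS22,HLW24} has shown that the right size is near-linear in $k$.

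Our paper concerns clustering with constraints. A center may have a capacity, or each cluster may have to represent protected groups in given proportions~\cite{CKLV17,BCFN19}. A point is then no longer served by its nearest center. The cost becomes the value of an assignment problem that couples all points, and the usual sampling arguments do not apply.

\emph{We show that the coupling is almost harmless. Any good vanilla solution can be turned into a coreset of size near-linear in $k$ that works for all such constraints at once. The dependence of its size on the number of groups is nearly the best possible.}

Coresets with this guarantee were introduced by Schmidt et al.~\cite{SSS19} for fairness and by Cohen-Addad and Li~\cite{CL19} for capacities, and were improved in~\cite{HJV19,BFS21,BCJ22,HLLW25}. These works leave three gaps: (a) every bound that is not exponential in the dimension is at least quadratic in $k$; (b) with groups, one builds a separate coreset for each of the $\Gamma$ combinations of groups that occur, and $\Gamma$ can be exponential in the number of groups; and (c) we know of no lower bound showing that either loss is real. We address all three.

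\medskip\noindent\textbf{Our coreset notion.}
As in earlier work, we prescribe \emph{quotas}: how much weight each center receives in total, and how much from each group. A coreset must preserve the cost of the cheapest assignment for all centers and all quotas. Upper and lower bounds on cluster sizes, and the fairness constraints of~\cite{CKLV17,BCFN19}, only restrict which quotas are allowed. One coreset therefore serves for all of them, and the constraints are never relaxed.

\medskip\noindent\textbf{Our results.}
For $k$-median and $k$-means with $N$ candidate centers, \emph{we construct coresets of size $2k\Gamma+\tO(k(\ell+\log N)\eps^{-2})$} (Theorem~\ref{thm:main}). In doubling metrics, $\log N$ is replaced by the doubling dimension. In Euclidean space, it is replaced by $\eps^{-1}$ for $k$-median and by $\eps^{-2}$ for $k$-means. The theorem also covers every fixed power of the distance. We then show that \emph{$\Omega(k\Gamma)$ points are necessary, and so are $\Omega(k\ell\eps^{-2})$ points when $k\ge\eps^{-2}$} (Theorem~\ref{thm:lower}). The remaining term is necessary even without constraints~\cite{CLSS22,HLW24}.

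Our construction resembles the two-step method of Bera, Chakrabarty, Flores and Negahbani~\cite{BCFN19}. They first solve the vanilla problem. Its optimum is a lower bound on the constrained one, and the triangle inequality reroutes a fair solution to the vanilla centers. They then round an assignment LP while controlling the cost and the count of each group at each center. We also begin with a vanilla solution, and we borrow the idea of rounding, but round the \emph{weights of the points} in place of the assignment. Rerouting through the vanilla centers bounds the error made in each small bundle of points. To add up these errors we pass to the dual of the assignment LP. It has only $k(\ell+1)$ prices, and once they are fixed, the cost is again a sum over the points. All vanilla clusters share the same prices, so the errors in different clusters cancel. This is what saves a factor of $k$.

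\medskip\noindent\textbf{Comparison with recent works.}
The bounds of Schmidt et al.~\cite{SSS19} and Huang, Jiang and Vishnoi~\cite{HJV19} are exponential in the dimension. Cohen-Addad and Li~\cite{CL19} and Bandyapadhyay, Fomin and Simonov~\cite{BFS21} obtain size $\Gamma k^2\,\mathrm{poly}(\eps^{-1}\log n)$ in general metrics. For capacitated Euclidean $k$-median, Braverman et al.~\cite{BCJ22} removed the dependence on $n$ with size $\tO(k^3\eps^{-6})$.

The closest work, and to our knowledge the state of the art (see also the account in~\cite{CMD26}), is that of Huang, Li, Lu and Wu~\cite{HLLW25}. For Euclidean $k$-median they obtain $\tO(k^2\eps^{-4})$ with capacities, and $\Gamma$ times this with groups. Our bounds are $\tO(k\eps^{-3})$ and $2k\Gamma+\tO(k\ell\eps^{-2}+k\eps^{-3})$. Their framework also treats outliers and fault tolerance, which we do not consider.

\subsection{Other related works}

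Building a coreset around an approximate vanilla solution goes back to~\cite{HM04,Chen09}. Feldman and Langberg~\cite{FL11} measure a point's cost relative to that of its vanilla center. Our treatment of distant centers is inspired by~\cite{CSS21}, chaining over terminal embeddings is from~\cite{CLSS22}, and iterated size reduction is from~\cite{BJKW21}.

Dual prices for capacitated assignment are classical~\cite{AHA98}, and duality is a standard way to bound the sampling error of optimal transport~\cite{HSM24}. Our rounding step is a simple case of balanced sampling~\cite{DT04}. Our second lower bound is modeled on those for cut sparsifiers~\cite{ACK16}.

\section{Preliminaries}

Let $(\mathcal X,d)$ be a metric space and $F\subseteq\mathcal X$ a set of candidate centers. Let $P$ be a set of $n$ clients located in $\mathcal X$, with positive weights $\omega_p$. Several clients may share a location. There are $\ell\ge0$ groups $P_1,\dots,P_\ell\subseteq P$, which may overlap, and we put $P_0=P$. The \emph{type} of $p$ is the vector $t_p\in\{0,1\}^{\{0,\dots,\ell\}}$ indicating the sets $P_i$ that contain $p$. The number of distinct types is $\Gamma$.

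Fix $z\ge1$ and put $\zeta=\max\{2,z\}$. The cases $z=1$ and $z=2$ are $k$-median and $k$-means. Constants in $O(\cdot)$ may depend on $z$. In the upper bounds we may assume that $\eps$ is below a small constant.

\begin{definition}[\textsc{Constrained Coreset} problem]
Consider weights $v:P\to\R_{\ge0}$, cost functions $f_1,\dots,f_k:P\to\R_{\ge0}$, and \emph{quotas} $M_1,\dots,M_k\in\R^{\ell+1}$. Define
\begin{equation}\tag{LP}
\cost_v(f,M)=\min\Big\{\sum_{p,j}x_{pj}f_j(p)\;:\;x\ge0,\ \ \sum_jx_{pj}=v_p\ \ \forall p,\ \ \sum_px_{pj}t_p=M_j\ \ \forall j\Big\},
\end{equation}
with value $\infty$ if the program is infeasible. For $C=(c_1,\dots,c_k)\in F^k$, we write $\cost_v(C,M)$ for the case $f_j(p)=d(p,c_j)^z$. An \emph{$\eps$-coreset} is a vector $u:P\to\R_{\ge0}$ such that
\[
(1-\eps)\cost_\omega(C,M)\le\cost_u(C,M)\le(1+\eps)\cost_\omega(C,M)\qquad\text{for all $C$ and $M$.}
\]
Its \emph{size} is the number of clients with $u_p>0$.
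\end{definition}

Capacitated clustering is the case $\ell=0$. Minimizing over $M$ shows that a constrained coreset is also a vanilla coreset. A coreset for the instance whose groups are the $\Gamma$ types is a coreset for the original groups, so one may always assume $\ell\le\Gamma$.

We use a black box that returns at most $k$ centers from $P$ whose vanilla cost is within a constant factor of the best vanilla cost of $k$ points of $\mathcal X$. Local search~\cite{GT08} provides one, since restricting the centers to $P$ loses at most a factor $2^z$.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be any of the following that applies:
\begin{enumerate}
\item[(i)] $\log|F|$, if $F$ is finite;
\item[(ii)] the doubling dimension $\ddim$ of $\mathcal X$;
\item[(iii)] $\eps^{-2}$, if $\mathcal X$ is Euclidean;
\item[(iv)] $\eps^{-1}$, if $\mathcal X$ is Euclidean and $z=1$.
\end{enumerate}
Put $T=k(\ell+1+\Lambda)\eps^{-\zeta}$. With probability at least $3/4$, we can compute an $\eps$-coreset of size
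\[
2k\Gamma+O\big(T\log^3(k\Gamma+T)\big),
\]
using polynomially many arithmetic operations and $O(\log\log n)$ calls to the black box.
\end{theorem}

The notation $\tO$ hides this logarithmic factor, which does not depend on $n$. The terms caused by the groups cannot be avoided.

\begin{theorem}\label{thm:lower}
Let $z\ge1$.
\begin{enumerate}
\item[(a)] For $k\ge2$ and any set of $\Gamma$ types, there is an instance on the line for which every $\eps$-coreset has size at least $\lfloor k/2\rfloor\Gamma$.
\item[(b)] For $\ell\ge1$, $\eps\le10^{-3}$ and $k\ge\eps^{-2}$, there is an instance with $\ell$ disjoint groups, in a metric with $O(k^2)$ points, for which every $\eps$-coreset has size $\Omega(k\ell\eps^{-2})$.
\end{enumerate}
\end{theorem}

Vanilla coresets need $\Omega(k\eps^{-2}\log N)$ points in $N$-point metrics and $\Omega(k\eps^{-2}\ddim)$ points in doubling metrics, for $N$ and $\ddim$ sufficiently large~\cite{CLSS22}. In that range, for $k\ge\eps^{-2}$ and $\ell\le\Gamma$, the optimal size for fair $k$-median and $k$-means is therefore
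\[
\widetilde\Theta\big(k\Gamma+k(\ell+\Lambda)\eps^{-2}\big).
\]
In Euclidean space, vanilla coresets need $\Omega(k\eps^{-z-2})$ points when $k=\Omega(\eps^{-z-2})$~\cite{HLW24}. Theorem~\ref{thm:main} matches this for capacitated clustering when $z=1$ or $z\ge2$.

\section{Algorithm for the \textsc{Constrained Coreset} problem}

The algorithm splits the vanilla clusters into bundles of small cost, and then reduces each bundle to at most two clients. It has one parameter $m\ge1$.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1:} \textsc{Sparsify}$(P,\omega,m)$
\begin{enumerate}
\item Run the black box. Let $a(p)\in P$ be the returned center nearest to $p$. Put $r_p=d(p,a(p))$, $A=\sum_p\omega_pr_p^z$ and $\tau=A/m$.
\item Partition $P$ into at most $k\Gamma$ \emph{cells} according to $(a(p),t_p)$.
\item Partition each cell into \emph{bundles}, where a bundle $S$ has cost $\tau_S=\sum_{p\in S}\omega_pr_p^z$. A client with $\omega_pr_p^z>\tau/2$ forms a \emph{heavy} bundle by itself. Pack the other clients into \emph{light} bundles, closing a bundle as soon as its cost exceeds $\tau/2$.
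\item Set $u=\omega$. Independently in each bundle, while three of its clients have positive weight:
\begin{enumerate}
\item choose $y\ne0$ supported on these three with $\sum y_p=\sum y_pr_p^z=0$;
\item let $\alpha,\beta>0$ be maximal with $u+\alpha y\ge0$ and $u-\beta y\ge0$;
\item replace $u$ by $u+\alpha y$ with probability $\beta/(\alpha+\beta)$, and by $u-\beta y$ otherwise.
\end{enumerate}
\item Return $u$.
\end{enumerate}
\end{minipage}}
\end{center}

Each move in Step 4 has mean zero and removes a client from the support. All bundles except at most one per cell cost more than $\tau/2$. Hence $u$ has size at most $2k\Gamma+4m$, and $\E u=\omega$.

Call $v:S\to\R_{\ge0}$ \emph{admissible} for a bundle $S$ if
\[
v(S)=\omega(S)\qquad\text{and}\qquad\sum_{p\in S}v_pr_p^z=\tau_S.
\]
Both $\omega$ and $u$ are admissible for every bundle. Heavy bundles keep their weights, and light bundles have $\tau_S\le\tau$. If $A=0$ the output is exact, so assume $A>0$. Since every assignment costs at least the vanilla optimum,
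\begin{equation}\label{eq:vanilla}
A=O(\cost_\omega(C,M))\qquad\text{for all $C$ and $M$.}
\end{equation}

\subsection{Reducing quotas to prices}

We first analyze the algorithm in terms of a finite approximation of the candidate centers. The algorithm never computes this approximation.

\begin{definition}[Nets]
A \emph{profile} is a function $\pi:P\to\R_{\ge0}$ with $|\pi(p)-\pi(q)|\le2d(p,q)$. A set $\Pi$ of profiles is a \emph{$\gamma$-net} if for every $c\in F$ there are $\pi\in\Pi$ and $s\ge0$ such that
\[
d(p,c)^z\le\pi(p)^z+s\le(1+\gamma)d(p,c)^z\qquad\text{for all }p\in P.
\]
\end{definition}

\begin{theorem}\label{thm:round}
Let $\Pi$ be an $\eps$-net, and let $K\ge k\ln|\Pi|+k(\ell+1)\ln(nk^2+1)+\ln(30n)$. With probability at least $1-1/(10n)$, \textsc{Sparsify} with $m=K\eps^{-\zeta}$ returns an $O(\eps)$-coreset.
\end{theorem}

Fix cost functions $f$. For \emph{prices} $w=(w_1,\dots,w_k)\in\R^{k(\ell+1)}$, put
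\[
g_w(p)=\min_j\big(f_j(p)-\langle w_j,t_p\rangle\big).
\]
Let $D_w(p)$ be the smallest value of $f_j(p)$ among the indices $j$ that attain this minimum. If (LP) is feasible, duality gives
\begin{equation}\label{eq:dual}
\cost_v(f,M)=\max_w\Big(\sum_pv_pg_w(p)+\sum_j\langle w_j,M_j\rangle\Big).
\end{equation}
Only a few price vectors are needed, whatever $v$ and $M$ are.

\begin{claim}\label{clm:few}
Given $h$ hyperplanes in $\R^\nu$, there is a set $\cW$ of at most $(h+1)^\nu$ points with the following property. Every function that is bounded above, and affine on each closed cell of the arrangement, attains its maximum on $\cW$.
\end{claim}
\begin{proof}
Choose one point from every nonempty intersection of at most $\nu$ of the hyperplanes, including $\R^\nu$ itself. On each closed cell the function attains its maximum on a minimal face, and it is constant on that face. Every minimal face is one of these intersections.
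\end{proof}

Let $\cW(f)$ be this set for the at most $nk^2$ hyperplanes
\[
f_j(p)-\langle w_j,t_p\rangle=f_{j'}(p)-\langle w_{j'},t_p\rangle\qquad(p\in P,\ j\ne j').
\]
Then $|\cW(f)|\le(nk^2+1)^{k(\ell+1)}$, and the maximum in~\eqref{eq:dual} is always attained on $\cW(f)$. Say that the output $u$ is \emph{accurate at} $(f,w)$ if
\begin{equation}\label{eq:acc}
\Big|\sum_p(u_p-\omega_p)g_w(p)\Big|\le O(\eps)\Big(A+\sum_pv_pD_w(p)\Big)\qquad\text{for both }v\in\{\omega,u\}.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $C\in F^k$. Suppose that $f_j(p)+s_j\in(1\pm O(\eps))d(p,c_j)^z$ for all $p$ and $j$, where $s_j\ge0$ are constants. If $u$ is accurate at $(f,w)$ for every $w\in\cW(f)$, then $\cost_u(C,M)\in(1\pm O(\eps))\cost_\omega(C,M)$ for every $M$.
\end{lemma}
\begin{proof}
Feasibility of (LP) depends only on the total weight of each type, which $u$ preserves. So assume that both programs are feasible.

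Let $w\in\cW(f)$ be optimal in~\eqref{eq:dual} for $\omega$. By complementary slackness, an optimal assignment sends $p$ only to indices that attain $g_w(p)$. Hence $\sum_p\omega_pD_w(p)\le\cost_\omega(f,M)$. Using the same $w$ in the dual for $u$, and applying~\eqref{eq:acc} with $v=\omega$, gives
\[
\cost_u(f,M)\ge\cost_\omega(f,M)-O(\eps)\big(A+\cost_\omega(f,M)\big).
\]
The same argument, with optimal prices for $u$ and with $v=u$, gives this inequality with $u$ and $\omega$ exchanged. Thus the two costs differ by $O(\eps)(A+\cost_\omega(f,M))$.

The shifts $s_j$ add the same nonnegative amount $\sum_js_jM_j(0)$ to both costs. Replacing $f_j+s_j$ by $d(\cdot,c_j)^z$ changes each cost by a factor $1\pm O(\eps)$. Finally, \eqref{eq:vanilla} absorbs the term $A$.
\end{proof}

One more adjustment is needed. If a center is very far from $p$, we serve $p$ as though it were located at $a(p)$. Formally, the \emph{flattening} of a profile $\pi$ is
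\[
f(p)=\begin{cases}\pi(a(p))^z&\text{if }\pi(a(p))>r_p/\eps,\\ \pi(p)^z&\text{otherwise.}\end{cases}
\]
Since $|\pi(p)-\pi(a(p))|\le2r_p$, we have $f(p)\in(1\pm O(\eps))\pi(p)^z$.

\begin{lemma}\label{lem:fixed}
Let $f_1,\dots,f_k$ be the flattenings of fixed profiles $\pi_1,\dots,\pi_k$, and fix $w$. If $m=K\eps^{-\zeta}$, then $u$ is accurate at $(f,w)$ with probability at least $1-3e^{-K}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemma~\ref{lem:fixed} to every tuple in $\Pi^k$ and every $w$ in the corresponding set $\cW(f)$. These choices do not depend on the randomness in Step 4. By the choice of $K$, the total failure probability is at most $1/(10n)$. Lemma~\ref{lem:transfer} then applies to every $C$.
\end{proof}

\subsection{Analysis for fixed prices}

We prove Lemma~\ref{lem:fixed} from two claims. The first bounds the error within a bundle by rerouting through its vanilla center. The second adds up the errors. Write $g=g_w$ and $D_p=D_w(p)$.

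\begin{claim}\label{clm:bundle}
Every light bundle $S$ has a client $q$ such that, for every admissible $v$,
\[
\Big(\sum_{p\in S}v_p|g(p)-g(q)|\Big)^2\le O(\eps^{2-\zeta}\tau)\cdot\min\Big\{\tau_S+\sum_{p\in S}v_pD_p,\ \eps^{-\zeta}\tau\Big\}.
\]
\end{claim}
\begin{proof}
Let $a$ be the vanilla center of $S$. We first show that, for every $p\in S$ and every $j$,
\begin{equation}\label{eq:point}
|f_j(p)-\pi_j(a)^z|^2\le O(\eps^{2-\zeta})\,r_p^z\min\{r_p^z+\pi_j(a)^z,\ \eps^{-z}r_p^z\}.
\end{equation}
Write $r=r_p$ and $y=\pi_j(a)$. The left side is zero unless $r>0$ and $y\le r/\eps$. In that case it is at most
\[
\big(2zr(y+2r)^{z-1}\big)^2=4z^2r^z(y+2r)^z\Big(\frac{y+2r}{r}\Big)^{z-2}.
\]
The last factor is at most $(3/\eps)^{\zeta-2}$, and $(y+2r)^z=O(\min\{r^z+y^z,\eps^{-z}r^z\})$. This proves~\eqref{eq:point}.

Let $j(p)$ be an index attaining $g(p)$ with $f_{j(p)}(p)=D_p$, and put $E_p=\pi_{j(p)}(a)^z$. In both cases of the flattening, $E_p=O(D_p+r_p^z)$. Define
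\[
I=\{p\in S:r_p^z\le2\tau_S/\omega(S)\},
\]
and let $q$ minimize $E_q$ over $I$. Markov's inequality gives $v(I)\ge\omega(S)/2$ for every admissible $v$. Therefore
\begin{equation}\label{eq:ref}
\omega(S)E_q\le2\sum_{p\in S}v_pE_p.
\end{equation}

All clients of $S$ have the same type, so they face the same prices. Hence
\[
f_{j(p)}(p)-f_{j(p)}(q)\le g(p)-g(q)\le f_{j(q)}(p)-f_{j(q)}(q).
\]
Put $\sigma_p=r_p^z+2\tau_S/\omega(S)$, which is at least $\max\{r_p^z,r_q^z\}$. Applying~\eqref{eq:point} to both $p$ and $q$ yields
\[
|g(p)-g(q)|^2\le O(\eps^{2-\zeta})\,\sigma_p\min\{\sigma_p+E_p+E_q,\ \eps^{-z}\sigma_p\}.
\]
For admissible $v$ we have $\sum_pv_p\sigma_p=3\tau_S$. By Cauchy--Schwarz and~\eqref{eq:ref}, the left side of the claim is at most
\[
O(\eps^{2-\zeta}\tau_S)\min\Big\{\tau_S+\sum_{p\in S}v_pE_p,\ \eps^{-z}\tau_S\Big\}.
\]
It remains to use $\sum_pv_pE_p=O(\tau_S+\sum_pv_pD_p)$, $\tau_S\le\tau$ and $z\le\zeta$.
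\end{proof}

\begin{claim}\label{clm:conc}
Let $(X_S,Y_S)$ be independent pairs of random variables with $0\le Y_S\le B$ and $X_S^2\le\eta^2BY_S$. With probability at least $1-3e^{-K}$,
\[
\Big|\sum_S(X_S-\E X_S)\Big|\le\eta\Big(\min\Big\{\sum_SY_S,\ \sum_S\E Y_S\Big\}+4KB\Big).
\]
\end{claim}
\begin{proof}
Put $\mu=\sum_S\E Y_S$. The total variance of the $X_S$ is at most $\eta^2B\mu$, and $|X_S-\E X_S|\le2\eta B$. By Bernstein's inequality, with probability at least $1-2e^{-K}$ the deviation is at most
\[
\eta\sqrt{2KB\mu}+\tfrac43\eta KB\le\eta(\mu/2+3KB).
\]
By the lower-tail Chernoff bound, with probability at least $1-e^{-K}$ we have $\sum_SY_S\ge\mu-\sqrt{2KB\mu}\ge\mu/2-KB$. The two bounds give the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
Put $B=\eps^{-\zeta}\tau$, so that $KB=A$. For each light bundle $S$, take $q$ from Claim~\ref{clm:bundle} and define
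\[
X_S=\sum_{p\in S}u_p(g(p)-g(q)),\qquad Y_S=\min\Big\{\tau_S+\sum_{p\in S}u_pD_p,\ B\Big\}.
\]
Claim~\ref{clm:bundle} says that $X_S^2\le O(\eps^2)BY_S$. Since $u(S)=\omega(S)$ and $\E u=\omega$,
\[
\sum_S(X_S-\E X_S)=\sum_p(u_p-\omega_p)g(p).
\]
Moreover, $\sum_SY_S\le A+\sum_pu_pD_p$ and $\sum_S\E Y_S\le A+\sum_p\omega_pD_p$. Claim~\ref{clm:conc} with $\eta=O(\eps)$ now gives~\eqref{eq:acc}.
\end{proof}

\subsection{Nets and size reduction}\label{sec:nets}

It remains to find small nets and to remove the dependence on $n$. For Euclidean space we use the following embedding.

\begin{theorem}[Narayanan and Nelson~\cite{NN19}]\label{thm:terminal}
For every set $P$ of $n$ points in a Euclidean space $\mathcal X$ and every $\gamma\in(0,1)$, there is a map $\varphi$ from $\mathcal X$ to Euclidean space of dimension $O(\gamma^{-2}\log 2n)$ such that
\[
\|x-p\|\le\|\varphi(x)-\varphi(p)\|\le(1+\gamma)\|x-p\|\qquad\text{for all }x\in\mathcal X,\ p\in P.
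\]
\end{theorem}

\begin{lemma}\label{lem:nets}
For $\gamma\in(0,1]$ there is a $\gamma$-net $\Pi$ for which $\log|\Pi|$ is at most $\log|F|$ in case (i), $O(\log2n+\ddim\cdot\log(2/\gamma))$ in case (ii), and $O(\gamma^{-2}\log(2n)\log(2/\gamma))$ in Euclidean space.
\end{lemma}
\begin{proof}
In case (i), take the functions $d(\cdot,c)$ for $c\in F$. In the other cases, let $\delta$ be a small constant multiple of $\gamma$. It suffices to approximate within $1\pm O(\delta)$ by $(1+\delta)$-Lipschitz functions, and then scale up by $1+O(\delta)$.

Consider case (ii). Let $p_0$ be a client nearest to $c$, and put $y=d(c,p_0)$. Suppose first that $y=0$, or that no client has distance in $[\delta y,y/\delta]$ from $p_0$. Then
\[
d(p,p_0)^z+y^z\in(1\pm O(\delta))d(p,c)^z\qquad\text{for all }p,
\]
so the profile $d(\cdot,p_0)$ works with shift $y^z$.

Otherwise some client has distance $R\in[\delta y,y/\delta]$ from $p_0$, and $c$ lies in the ball of radius $R/\delta$ around $p_0$. This ball is covered by $\delta^{-O(\ddim)}$ balls of radius $\delta^2R$. The center $c'$ of one of them satisfies $d(c,c')\le\delta y\le\delta\,d(p,c)$ for all $p$, so $d(\cdot,c')$ works with shift zero. There are at most $n^2$ choices of $(p_0,R)$.

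In Euclidean space, apply this construction to $\varphi(P)$, where $\varphi$ is given by Theorem~\ref{thm:terminal} with precision $\delta$. The target space has doubling dimension $O(\delta^{-2}\log2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $T(\eps)$ for $T$. With probability at least $1-1/(10n)$, one call to \textsc{Sparsify} gives an $\eps$-coreset of size
\begin{equation}\label{eq:one}
2k\Gamma+O\big(T(\eps)\log^3(2nk/\eps)\big).
\end{equation}
In cases (i)--(iii) this follows from Theorem~\ref{thm:round} and Lemma~\ref{lem:nets}, after scaling $\eps$ by a constant. In case (iv) it is Theorem~\ref{thm:median} below.

Put $s=2k\Gamma+T(\eps)$, and let $n_0$ be a large constant. While the current support size $n$ exceeds $\max\{s^4,n_0\}$, replace the current weights by a coreset of precision $\eps/\log_2n$. By~\eqref{eq:one}, the new size is at most $s(\log n)^{O(1)}\le\sqrt n$. Thus $\log n$ at least halves in every round. There are $O(\log\log n)$ rounds, and their precisions sum to at most $\eps$.

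Finish with one call of precision $\eps$. The result is an $O(\eps)$-coreset of size $2k\Gamma+O(T\log^3s)$. The failure probabilities sum to less than $1/4$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{remark}
For unit weights, disjoint groups and integer quotas, (LP) is a network flow problem and has an integral optimum. The coreset then preserves the cost of integral assignments. For overlapping groups, one can obtain the same guarantee by using the types as groups. Alternatively, if each client lies in at most $\Delta$ groups, the rounding of~\cite{BCFN19} makes a fractional fair assignment integral at no extra cost, with additive violation $4\Delta+3$.
\end{remark}

\section{Euclidean $k$-median}

For $z=1$, using nets of several precisions together saves a further factor of $1/\eps$.

\begin{theorem}\label{thm:median}
Let $\mathcal X$ be Euclidean and $z=1$. With probability at least $1-1/(10n)$, \textsc{Sparsify} with $m=k(\ell+1+\eps^{-1})\eps^{-2}\log^3(2nk/\eps)$ returns an $O(\eps)$-coreset.
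\end{theorem}

The proof rests on a bound for the difference of two price functions.

\begin{lemma}\label{lem:diff}
Fix $\eta\in(0,1]$ and two $k$-tuples $f,f'$ of functions that are $4$-Lipschitz on every bundle. With probability at least $1-3(2nk^2+1)^{2k(\ell+1)}e^{-K}$, the following holds for all prices $w,w'$ and both $v\in\{\omega,u\}$. If $H=g_w-g'_{w'}$, where $g'$ is defined from $f'$, then
\[
\Big|\sum_p(u_p-\omega_p)H(p)\Big|\le O\Big(\eta\sum_pv_p|H(p)|+K\tau/\eta\Big).
\]
\end{lemma}
\begin{proof}
First fix $(w,w')$. In a light bundle $S$, let $q$ minimize $r_q$. The function $H$ is $8$-Lipschitz on $S$, so every admissible $v$ satisfies
\begin{equation}\label{eq:lip}
\sum_{p\in S}v_p|H(p)-H(q)|\le8\sum_{p\in S}v_p(r_p+r_q)\le16\tau.
\end{equation}
Put $Y_S=\min\{\tau,\sum_{p\in S}u_p|H(p)|\}$, and distinguish two cases.
\begin{itemize}
\item If $\omega(S)|H(q)|\le17\tau$, put $X_S=\sum_{p\in S}u_pH(p)$. Then $|X_S|\le33Y_S$.
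\item Otherwise, put $X_S=\sum_{p\in S}u_p(H(p)-H(q))$. Then $|X_S|\le16\tau$ and $Y_S=\tau$.
\end{itemize}
The case does not depend on $u$, and in both cases $X_S^2\le33^2\tau Y_S$. Apply Claim~\ref{clm:conc} with $B=\tau/\eta^2$ and with $33\eta$ in place of $\eta$. This gives the desired inequality for $(w,w')$ with probability at least $1-3e^{-K}$.

Now let $(w,w')$ vary. At each client, $g$ and $g'$ together involve $2k$ affine functions of $(w,w')$. Their pairwise equalities define at most $2nk^2$ hyperplanes in total. On each cell of this arrangement, every $H(p)$ and every $|H(p)|$ is affine. For either sign and either $v$, the function
\[
\pm\sum_p(u_p-\omega_p)H(p)-33\eta\sum_pv_p|H(p)|
\]
is thus affine on each cell, and it is bounded above by~\eqref{eq:lip}. By Claim~\ref{clm:few}, a union bound over $(2nk^2+1)^{2k(\ell+1)}$ fixed points suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:median}]
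Let $L=\lceil\log_2(1/\eps)\rceil$. For $0\le i\le L$, put $\gamma_i=2^{-i}$ and take a $\gamma_i$-net $\Pi_i$ from Lemma~\ref{lem:nets}. Given $C$, let $f^i_j$ be the shifted profile from $\Pi_i$ that approximates $d(\cdot,c_j)$, multiplied by $1+\gamma_i$ if $i<L$. These functions are $4$-Lipschitz and satisfy
\[
f^L_j\le f^i_j\le(1+3\gamma_i)f^L_j.
\]
Also put $f^{-1}_j(p)=f^0_j(a(p))$.

Fix any prices $w$. Let $g^i$ be the function $g_w$ for $f^i$, and let $D_p$ be $D_w(p)$ for $f^L$. Evaluating $g^i(p)$ at the index that defines $D_p$ shows that
\[
g^L(p)\le g^i(p)\le g^L(p)+3\gamma_iD_p\qquad(i\ge0).
\]
Also, $|g^0(p)-g^{-1}(p)|\le4r_p$. Thus the differences $H_i=g^i-g^{i-1}$, for $0\le i\le L$, satisfy $|H_i(p)|\le6\gamma_i(D_p+r_p)$. The function $g^{-1}$ is constant on each bundle, so
\[
\sum_p(u_p-\omega_p)g^L(p)=\sum_{i=0}^L\sum_p(u_p-\omega_p)H_i(p).
\]

Additive shifts can be absorbed into the prices, because $t_p(0)=1$. Up to shifts, the pair $(f^i,f^{i-1})$ has at most $(|\Pi_i||\Pi_{i-1}|)^k$ values, where $|\Pi_{-1}|=1$. Apply Lemma~\ref{lem:diff} to all these pairs, with
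\[
\eta_i=\frac{\eps}{(L+1)\gamma_i}\le1,\qquad K_i=\Theta\big(k(\ell+1+\gamma_i^{-2})\log^2(2nk/\eps)\big).
\]
For a large enough constant in $K_i$, the total failure probability is at most $1/(10n)$. Otherwise, for all $C$, all $w$ and both $v\in\{\omega,u\}$,
\[
\Big|\sum_p(u_p-\omega_p)g^L(p)\Big|\le O(\eps)\Big(A+\sum_pv_pD_p\Big)+O\Big(\frac{(L+1)\tau}{\eps}\sum_iK_i\gamma_i\Big).
\]
We have $\sum_iK_i\gamma_i=O(k(\ell+1+\eps^{-1})\log^2(2nk/\eps))$ and $\tau=A/m$. The last term is therefore $O(\eps A)$. So $u$ is accurate at $(f^L,w)$ for every $w$, and Lemma~\ref{lem:transfer} applies.
\end{proof}

\section{Lower bounds}

All clients in this section have unit weight.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Take $\lfloor k/2\rfloor$ distinct locations, and place one client of each type at each location. Open two centers at every location. If $k$ is odd, add a center with quota zero.

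Suppose that a coreset $u$ omits a client $p$. Assign $p$ alone to one center $c_j$ at its location, and assign every other client to another center at its own location. The resulting quotas have cost zero, and $M_j=t_p$. Under $u$ the cost must also be zero. Hence $t_p$ is a nonnegative combination of the types of the other clients at this location.

Coordinate $0$ shows that this combination is convex. That is impossible, because a $0/1$ vector is not a convex combination of other $0/1$ vectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Put $b=\lfloor(k-1)/2\rfloor$ and $h=(10^3\eps)^{-2}$, so that $1\le h\le b/4$. The client locations are the entries of a $b\times b$ grid, and each group has one client at every entry. There is one center for each row, one for each column, and a further center $c_0$. If $k$ is even, repeat $c_0$ with quota zero. An entry is at distance $1$ from its row center and its column center. All other distances between distinct points are $2$.

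Suppose that $u$ is an $\eps$-coreset of size less than $\ell hb/8$. The quotas that send every client to $c_0$ must be feasible for $u$, so every group has $u$-weight $b^2$. At least half of the groups have at most $hb/4$ clients in the support. For such a group, let $Z=u-1$, viewed as a $b\times b$ matrix. A \emph{rectangle} is the product of a set of rows and a set of columns, and $Z(R)$ is the sum of the entries in $R$.

\begin{claim}\label{clm:rect}
Some rectangle $R$ has $|Z(R)|\ge10\eps b^2$.
\end{claim}
\begin{proof}
If at least $b/2$ rows have $u$-weight below $b/2$, then these rows form a rectangle with $Z(R)\le-b^2/4$.

Otherwise, at least $b/4$ rows have $u$-weight at least $b/2$ and at most $h$ entries in the support. In such a row, the entries of $Z$ on the support sum to at least $b/2-h\ge b/4$. The row of $Z$ therefore has Euclidean norm at least $b/(4\sqrt h)$.

Khintchine's inequality~\cite{Sza76} states that $\E|\langle x,\sigma\rangle|\ge\|x\|_2/\sqrt2$ for a uniform sign vector $\sigma$. So there are column signs, and then row signs, for which the signed sum of $Z$ is at least $b^2/(16\sqrt{2h})$. The signs divide the grid into four rectangles. One of them has $|Z(R)|\ge b^2/(100\sqrt h)=10\eps b^2$.
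\end{proof}

At least $\ell/4$ groups have such rectangles with the same sign. Call these groups \emph{selected}, and suppose first that the sign is positive.

Define quotas $M$ from the following assignment of the unit weights. In a selected group with rectangle $R=I\times J$, send each client outside $R$ to a center at distance $1$, choosing a row outside $I$ or a column outside $J$. Send all remaining clients, of all groups, to $c_0$.

In any assignment with these quotas, weight can be served at distance $1$ only if it belongs to a selected group and lies outside that group's rectangle. Under $u$ there is at least $10\eps b^2\cdot\ell/4$ less such weight. Therefore
\[
\cost_u(C,M)-\cost_\omega(C,M)\ge(2^z-1)\cdot\tfrac52\eps\ell b^2\ge\tfrac54\eps\cdot2^z\ell b^2>\eps\,\cost_\omega(C,M),
\]
which is a contradiction.

If the sign is negative, define $M$ from the same assignment applied to the weights $u$. The same bound then holds for $\cost_\omega(C,M)-\cost_u(C,M)$, which is again a contradiction. Hence the size is at least $\ell hb/8=\Omega(k\ell\eps^{-2})$.
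\end{proof}

\begin{remark}
Our results do not determine the exact dependence on $\eps$ when $k$ is small compared with powers of $1/\eps$. In that range, vanilla Euclidean $k$-median and $k$-means have coresets of size $\tO(k^{4/3}\eps^{-2})$ and $\tO(k^{3/2}\eps^{-2})$~\cite{HLW24}. We do not know whether these bounds survive constraints. The optimal dependence on $\ell$ for $k<\eps^{-2}$, and in Euclidean space, also remains open.
\end{remark}

\end{document}
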